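\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{claim}{Claim}
\newtheorem*{notation}{Notation}
\newtheorem*{thmA}{Theorem~\ref{thm:fixed}}
\newtheorem*{thmC}{Theorem~\ref{thm:main}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}

\title{Optimally Fair Multiparty Coin Flipping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Parties who distrust one another can flip a common coin, but a party who dislikes the emerging result can quit. Cleve showed in 1986 that, without an honest majority, this gives every $r$-round protocol a bias of $\Omega(1/r)$. His bound has been matched for two parties, and for a constant number of parties of whom fewer than two thirds are corrupted. With no limit on corruptions, the best bounds we know of are $O(\sqrt{\log r}/r)$ for three parties and $\tilde O(r^{-2/3})$ for four, with an exponent that tends to $1/2$ as parties are added.

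We show that Cleve's bound is tight for every constant number of parties. Under standard cryptographic assumptions, $t$ parties can flip a coin in $r$ rounds with bias $O(t^2 2^t/r)$, even if all but one of them are malicious.

The protocol spreads the risk of the coin over many rounds by a \emph{fixed rule} that ignores the current state, and it chooses this rule by solving a discounted allocation problem whose solution is geometric.
\end{abstract}

\section{Introduction}

Many distributed tasks begin with a random choice that nobody should control. A lottery needs a winning number, and a consensus protocol needs a leader. The simplest such task is \emph{coin flipping} \cite{Blum}, in which the parties must agree on one uniformly random bit. Cryptography can force the parties to follow a protocol for as long as they take part in it, but it cannot stop them from leaving. When half or more of the parties may be corrupted, leaving at a well-chosen moment is enough to bias the coin.

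This work determines how small that bias can be made, up to a constant factor, for any fixed number of parties. We first review the problem and the known protocols, and then describe our solution.

\subsection{Overview of Coin Flipping}

\paragraph{The cost of an abort.} The honest parties must output a common bit even if everyone else stops responding. At every moment they therefore need a \emph{backup}, from which they can finish on their own. An adversary may see the messages of a round before sending its own. It thus has slightly fresher information about the outcome than the backup reflects, and it can abort when the news is unfavorable. Cleve \cite{Cleve} proved that without an honest majority some efficient adversary always gains $\Omega(1/r)$ in this way, where $r$ is the number of rounds. A protocol with bias $O(1/r)$ is called \emph{optimally fair}.

\paragraph{Backups for groups.} With more than two parties, the survivors of an abort may still include corrupted parties. They cannot simply open a backup bit, because one of them could abort after seeing it. Their backup must let them run a whole fair protocol with the right expected outcome. On the other hand, a group may be entirely corrupted, in which case the adversary can read its backup at once. So the backup must also reveal little about the expected outcome.

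The question we study is whether these demands can be met together:
\begin{quote}
\emph{Is there an optimally fair coin-flipping protocol for every constant number of parties, with no limit on how many of them are corrupted?}
\end{quote}
The strongest results we know of for $t$ parties are the following.
\begin{itemize}
\item The majority protocol \cite{ABCGM,Cleve} has bias $O(t/\sqrt r)$.
\item Moran, Naor and Segev \cite{MNS} achieved $O(1/r)$ for $t=2$. Beimel, Omri and Orlov \cite{BOO} achieved it for constant $t$ when fewer than $2t/3$ parties are corrupted.
\item Haitner and Tsfadia \cite{HT} achieved $O(\log^3 r/r)$ for $t=3$. Alon and Omri \cite{AO} achieved the same bound for constant $t$ when fewer than $3t/4$ parties are corrupted.
\item For any number of corruptions and $3\le t\le\frac12\log\log r$, Buchbinder, Haitner, Levi and Tsfadia \cite{BHLT} achieved
\[
O\left(\frac{t^4\,2^t\sqrt{\log r}}{r^{1/2+1/(2^{t-1}-2)}}\right).
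\]
\end{itemize}
These results leave the question open for three parties, and leave a polynomial gap for four or more. In the other direction, Beimel, Haitner, Makriyannis and Omri \cite{BHMO} showed that the bias is $\tilde\Omega(1/\sqrt r)$ once $t\ge r^{\varepsilon}$, for any constant $\varepsilon>0$.

\subsection{Our Results}

We answer the question affirmatively. Our schedule of rounds has a parallel in the work of Fisch, Pass and shelat \cite{FPS} on sharing a mining reward among risk-averse miners. They restrict attention to rules that ignore the history of the pool, and show that this loses nothing in the steady state. Choosing a rule then amounts to maximizing a discounted sum $\sum_s\delta^s u(x_s)$ under a budget on $\sum_s x_s$. For $u(x)=x^\alpha$ with $0<\alpha<1$, the optimum is the geometric allocation $x_s\propto\delta^{s/(1-\alpha)}$. A similar allocation problem appears here, with the outcome of the coin as the risk to be spread and with rounds as the budget.

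\paragraph{Modeling aborts.} As in earlier work, we first design the protocol for a trusted dealer, and then replace the dealer by secure computation. The dealer draws the outcome and generates a stream of weak hints about it. After each hint it gives every group of parties a new backup. If a party aborts, the survivors start a new phase from their previous backup.

\paragraph{Fixed rules.} We measure the state of the coin by its log-odds $z$. In this coordinate a hint simply adds $\pm\Delta$ to the state, whatever the state is. The sizes of the hints are set in advance.

\begin{definition}
A \textbf{fixed rule} is a list of positive integers $(m_0,\dots,m_{L-1})$. It divides the hints into $L$ epochs, where epoch $s$ consists of $m_s$ hints of size $5/\sqrt{m_s}$. Its \textbf{discounted cost} is $C=\sum_{s=0}^{L-1}4^{-s}/m_s$.
\end{definition}

A dealer who follows a fixed rule never needs to know $z$. It can add the hints to noisy copies of $z$ and obtain noisy copies of the new state. So a backup need only contain a few noisy copies of $z$, one for each subgroup. Each copy carries two kinds of noise. The first kind is inherited and stays the same throughout a phase, which is why one copy suffices for all the rounds of that phase. The second kind is drawn afresh in every round, and it hides the latest hint. We choose the noises so that they always add up to a logistic variable, and the sign of a copy then has exactly the right distribution.

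\paragraph{Main Theorems.} Our first theorem bounds the bias of any fixed rule by its discounted cost. It is unconditional.

\begin{thmA}
For every fixed rule and every $t\ge2$, the dealer game has bias at most
\[
\tfrac{25}{2}(t-1)2^t\,C+(t-1)4^{-L}.
\]
\end{thmA}

The discount appears because each epoch shrinks the remaining uncertainty by a factor of four, so late aborts matter little. Minimizing $C$ is the problem of \cite{FPS} with $\delta=1/4$ and $u(x)=-1/x$, which is formally the case $\alpha=-1$. The solution is again geometric: each epoch should be half as long as the one before (Theorem~\ref{thm:geo}). Epochs of equal length would lose a logarithmic factor in this bound. Removing the dealer gives our main result, in which $\kappa$ is the security parameter.

\begin{thmC}
Under Assumption~\ref{as:mpc}, for all $2\le t=O(\log\kappa)$ and $r=\mathrm{poly}(\kappa)$ there is an efficient $t$-party, $r$-round coin-flipping protocol with bias $O(t^22^t/r)$ against any number of malicious parties.
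\end{thmC}

With Cleve's bound, the optimal bias is therefore $\Theta(1/r)$ for every constant $t\ge2$. The theorem also improves polynomially on the majority protocol for all $t\le(\frac12-\varepsilon)\log_2r$, whereas the protocol of \cite{BHLT} requires $t=O(\log\log r)$.

\paragraph{Earlier ideas.} The dealer and the secret-shared backups for groups come from \cite{MNS,BOO}. Haitner and Tsfadia \cite{HT} used a gradually changing expected outcome, gave more weight to early rounds, and made the backup of a pair the starting point of a smaller protocol. They also limited what such a backup reveals by drawing many values from one reused random sample. That device is the ancestor of our inherited noise. Passing a noisy expected outcome down a recursion appears in \cite{BHLT}. Bounding a likelihood ratio by adding Laplace noise is the basic step of differential privacy \cite{DMNS}, and the decomposition of a logistic variable into Laplace variables is classical. Our contribution is a form of backup that reproduces itself exactly from one phase to the next, so that no power of $r$ is lost at any depth.

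\section{The Model}

\subsection{Coin-Flipping Protocols}

There are $t$ parties, who communicate in synchronous rounds over private channels and a broadcast channel. A polynomial-time adversary corrupts a set $A\subsetneq[t]$ before the protocol starts. It controls these parties completely, and in each round it may wait for the honest messages before sending its own.

\begin{definition}
A \textbf{coin-flipping protocol} gives all parties the same uniformly random bit when all are honest. It has \textbf{bias} $\gamma$ if, against every adversary, the honest parties output a common bit except with negligible probability, and this bit equals $1$ with probability within $\gamma+\mathrm{negl}(\kappa)$ of $1/2$.
\end{definition}

We use secure computation with \emph{identifiable abort} \cite{IOZ}. In its ideal version, a trusted party receives the inputs and gives the corrupted parties their outputs. The adversary then either lets the honest parties receive their outputs, or names a corrupted party. In the second case the honest parties receive only that name. The adversary may also name a party instead of supplying inputs.

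\begin{assumption}\label{as:mpc}
There is a constant $c$ such that every polynomial-time randomized functionality can be computed in $c$ rounds with identifiable abort, against any number of corruptions. Moreover, there is a statistically binding, computationally hiding commitment scheme.
\end{assumption}

Enhanced trapdoor permutations and collision-resistant hash functions suffice for this \cite{GMW,BMR,Pass,Naor}; see \cite{BOO,CRSW} for the identification of the aborting party. The earlier protocols with bias below $1/\sqrt r$ rely on secure computation in the same way.

\subsection{The Dealer Game}

The game keeps an \emph{active set} $S$, initially $[t]$. It also keeps a \emph{package} $Y_T$ \emph{in force} for every nonempty $T\subseteq S$, which is the backup of the group $T$. The dealer samples the initial packages and shows them to nobody.

The game proceeds in phases. At the start of a phase the dealer uses $Y_S$, and nothing else, to sample a bit $b$. If $|S|=1$, then $b$ is the output. Otherwise the dealer also samples from $Y_S$ a package $Y_{T,i}$ for every nonempty $T\subsetneq S$ and every $1\le i<m$. We call these packages and the bit $b$ the \emph{table} of the phase. The phase has $m$ steps.
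\begin{itemize}
\item In step $i<m$ the adversary is shown $Y_{T,i}$ for all nonempty $T\subseteq A\cap S$. If it continues, then all the packages $Y_{T,i}$ come into force.
\item In step $m$ the adversary is shown $b$. If it continues, then $b$ is the output.
\item In any step, after seeing what is shown, the adversary may instead \emph{abort} by naming a party in $A\cap S$. That party is removed from $S$, the packages in force stay as they were before the step, and a new phase begins.
\end{itemize}
Honest parties are never removed, so $S\not\subseteq A$ at all times. The game has at most $(t-1)m$ steps. Its \emph{bias} is the supremum of $|\Pr[\text{output}=1]-1/2|$ over all $A$ and all adversaries, efficient or not.

\subsection{Log-Odds and Noise}

\begin{notation}
Let $\sigma(z)=1/(1+e^{-z})$ be the probability that has log-odds $z$. For $j\ge1$, let $\eta_j$ denote a Laplace variable with density $\frac j2e^{-j|u|}$. For $k\ge0$, let $R_k=\ln(G/G')$, where $G$ and $G'$ are independent Gamma variables with shape $k+1$. The summands in a sum of such variables are always independent, and $\sim$ denotes equality in distribution.
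\end{notation}

\begin{claim}\label{cl:noise}
For $0\le l<k$ we have $R_k+\eta_{l+1}+\dots+\eta_k\sim R_l$. For every real $z$ we have $\Pr[z+R_0>0]=\sigma(z)$.
\end{claim}
\begin{proof}
Let $G$ have shape $k+1$, and let $W$ be independent and uniform on $(0,1)$. For every real $v$,
\[
\E\bigl[(GW^{1/k})^{\mathrm{i}v}\bigr]=\frac{\Gamma(k+1+\mathrm{i}v)}{\Gamma(k+1)}\cdot\frac{k}{k+\mathrm{i}v}=\frac{\Gamma(k+\mathrm{i}v)}{\Gamma(k)},
\]
so $GW^{1/k}$ is a Gamma variable with shape $k$. If $W'$ is an independent copy of $W$, then $\frac1k\ln(W/W')\sim\eta_k$. Hence $R_k+\eta_k\sim R_{k-1}$, and the first statement follows by induction. For $k=0$ the variables $G,G'$ are exponential, so $\Pr[G>e^{-z}G']=\E[\exp(-e^{-z}G')]=\sigma(z)$.
\end{proof}

\subsection{The Fixed-Rule Dealer}

Fix a rule $(m_0,\dots,m_{L-1})$ and let $m=1+\sum_sm_s$. Divide the steps $1,\dots,m-1$ into consecutive epochs of lengths $m_0,\dots,m_{L-1}$, and put $\Delta_i=5/\sqrt{m_s}$ for each step $i$ of epoch $s$.

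\begin{definition}\label{def:dealer}
A package $Y_T$ has one real \textbf{entry} $Y_T[U]$ for each nonempty $U\subseteq T$. The initial entries are independent, with $Y_T[U]\sim R_{|T|}$. Given $y=Y_S$ with $|S|=k$, the \textbf{fixed-rule dealer} samples the table as follows.
\begin{enumerate}
\item Let $\theta\in\{-1,1\}$ be the sign of $y[S]+\eta_1+\dots+\eta_k$, and let $b=(1+\theta)/2$. If $k=1$, stop.
\item Given $\theta$, draw independent signs $\xi_1,\dots,\xi_{m-1}$ with $\Pr[\xi_i=\theta]=\sigma(\Delta_i)$. Let $d_i=\sum_{j\le i}\Delta_j\xi_j$.
\item For each $1\le i<m$, each nonempty $U\subsetneq S$ and each $2\le j\le k$, draw an independent copy $\eta_j^{U,i}$ of $\eta_j$. For $U\subseteq T\subsetneq S$, set
\begin{equation}\label{eq:update}
Y_{T,i}[U]=y[U]+d_i+\sum_{j=|T|+1}^{k}\eta_j^{U,i}.
\end{equation}
\end{enumerate}
\end{definition}

The signs $\xi_i$ are the hints. The entry $y[U]$ carries the inherited noise, and the last sum in \eqref{eq:update} is the fresh noise.

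\section{The Optimal Protocol}

This section bounds the bias of a fixed rule, finds the rule that minimizes the bound, and then removes the dealer. The results are as follows.

\begin{theorem}\label{thm:fixed}
For every fixed rule and every $t\ge2$, the dealer game has bias at most
\[
\tfrac{25}{2}(t-1)2^t\,C+(t-1)4^{-L}.
\]
\end{theorem}

\begin{theorem}\label{thm:geo}
Let $m=2^L$ with $L\ge1$. Among fixed rules with $L$ epochs and $m-1$ hints, the geometric rule $m_s=2^{L-1-s}$ is the unique minimizer of the discounted cost. With this rule the dealer game has bias at most $50\,t2^t/m$.
\end{theorem}

\begin{theorem}\label{thm:main}
Under Assumption~\ref{as:mpc}, for all $2\le t=O(\log\kappa)$ and $r=\mathrm{poly}(\kappa)$ there is an efficient $t$-party, $r$-round coin-flipping protocol with bias $O(t^22^t/r)$ against any number of malicious parties.
\end{theorem}

\subsection{One phase of a fixed rule}

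Fix the corrupted set $A$. We regard all of the adversary's random coins as part of its state. The analysis rests on the following invariant. It places no condition on the values of entries indexed by corrupted sets, since these never decide the output.

\begin{definition}\label{def:centered}
Consider the start of a phase with active set $S$. The \textbf{column} of a nonempty set $U\subseteq S$ is the family of entries in force $(Y_T[U]:U\subseteq T\subseteq S)$. The position is \textbf{centered at} $z\in\mathbb R$ if
\begin{enumerate}
\item the adversary's state and the columns of the sets $U\subseteq A$ are fixed, and
\item the columns of the sets $U\not\subseteq A$ are mutually independent, and each of their entries satisfies $Y_T[U]\sim z+R_{|T|}$.
\end{enumerate}
\end{definition}

Entries within one column may be dependent. Throughout this subsection the phase starts from a position centered at $z$, and $k=|S|\ge2$.

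\begin{notation}
For $0\le i<m$, let $z_i=z+d_i$ and $x_i=\sigma(z_i)$, where $d_0=0$. Let $\tau$ be the step at which the adversary aborts, with $\tau=\infty$ if it does not. Define
\[
X=\begin{cases}x_{\tau-1}&\text{if }\tau\le m,\\ b&\text{if }\tau=\infty.\end{cases}
\]
Let $\F_i$ be the $\sigma$-field generated by $\xi_1,\dots,\xi_i$ and by the variables $\eta_j^{U,i'}$ with $U\subseteq A$ and $i'\le i$. It determines everything the adversary sees and does in steps $1,\dots,i$.
\end{notation}

\begin{lemma}\label{lem:phase}
We have $|\E X-\sigma(z)|\le\lambda_k$, where $\lambda_k=\frac{25}{2}\,k2^{k-1}C+4^{-L}$.
\end{lemma}

\subsubsection{Proof of Lemma~\ref{lem:phase}}

We first check that $x_i$ is the conditional probability of the outcome. We then show that an abort in step $i$ gains only about a $\Delta_i^2$ fraction of the remaining uncertainty. Finally we show that this uncertainty falls geometrically with the epochs.

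\begin{claim}\label{cl:posterior}
For $0\le i<m$ we have $\Pr[b=1\mid\F_i]=x_i$.
\end{claim}
\begin{proof}
Since $S\not\subseteq A$, we have $y[S]\sim z+R_k$. Claim~\ref{cl:noise} gives $\Pr[b=1]=\sigma(z)$. Because $\sigma(\Delta)/\sigma(-\Delta)=e^{\Delta}$, observing $\xi_j$ multiplies the odds of $b=1$ by $e^{\Delta_j\xi_j}$. The other variables that generate $\F_i$ are independent of $(b,\xi_1,\dots,\xi_{m-1})$.
\end{proof}

\begin{claim}\label{cl:step}
Let $\Lambda=k2^{k-1}$. For $1\le i<m$,
\[
\bigl|\E[(b-x_{i-1})\one_{\tau=i}]\bigr|\le\tfrac12\Lambda\Delta_i^2\;\E\bigl[|b-x_{i-1}|\,\one_{\tau=i}\bigr].
\]
\end{claim}
\begin{proof}
Condition on $\F_{i-1}$, and write $x=x_{i-1}$ and $\Delta=\Delta_i$. Every package shown in step $i$ has $|T|\le k-1$, so each of its entries contains a summand $\eta_k^{U,i}$. What the adversary sees in this step is therefore determined by the vector
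\[
\bigl(\Delta\xi_i+\eta_k^{U,i}\bigr)_{\emptyset\ne U\subseteq A\cap S}
\]
and by the independent variables $\eta_j^{U,i}$ with $j<k$.

Let $\rho_+$ and $\rho_-$ be the probabilities of $\tau=i$ given $\xi_i=1$ and given $\xi_i=-1$. Conditioning also on $b$ does not change them. The vector above has fewer than $2^{k-1}$ coordinates. Changing $\xi_i$ shifts each coordinate by $2\Delta$, which changes its density by a factor of at most $e^{2\Delta k}$. So each of $\rho_+,\rho_-$ is at most $e^{2\Delta\Lambda}$ times the other, and
\[
|\rho_+-\rho_-|\le\tanh(\Delta\Lambda)\,(\rho_++\rho_-)\le\Delta\Lambda\,(\rho_++\rho_-).
\]
The probabilities of $\tau=i$ given $b=1$ and given $b=0$ are
\[
\pi_1=\sigma(\Delta)\rho_++\sigma(-\Delta)\rho_-,\qquad \pi_0=\sigma(-\Delta)\rho_++\sigma(\Delta)\rho_-.
\]
Thus $\pi_1+\pi_0=\rho_++\rho_-$ and $\pi_1-\pi_0=\tanh(\Delta/2)(\rho_+-\rho_-)$, which gives
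\[
|\pi_1-\pi_0|\le\tfrac12\Lambda\Delta^2(\pi_1+\pi_0).
\]
By Claim~\ref{cl:posterior},
\begin{align*}
\E[(b-x)\one_{\tau=i}\mid\F_{i-1}]&=x(1-x)(\pi_1-\pi_0),\\
\E[|b-x|\,\one_{\tau=i}\mid\F_{i-1}]&=x(1-x)(\pi_1+\pi_0).
\end{align*}
Taking expectations proves the claim.
\end{proof}

\begin{claim}\label{cl:discount}
For $0\le s\le L$, let $n_s=m_0+\dots+m_{s-1}$ be the number of hints before epoch $s$. Then
\[
\E\Bigl[\max_{n_s\le i<m}|b-x_i|\Bigr]\le4^{-s}.
\]
\end{claim}
\begin{proof}
Put $M_i=e^{-\theta z_i}$. Then $|b-x_i|=1/(1+e^{\theta z_i})\le\frac12\sqrt{M_i}$. Given $\theta$, the sequence $M_i$ is a positive martingale, because its increments are independent factors of mean
\[
\sigma(\Delta_i)e^{-\Delta_i}+\sigma(-\Delta_i)e^{\Delta_i}=1.
\]
Fix $n=n_s$ and condition on $\theta,\xi_1,\dots,\xi_n$. By Doob's maximal inequality, $\max_{i\ge n}\sqrt{M_i/M_n}$ exceeds $u\ge1$ with probability at most $u^{-2}$, so its expectation is at most $2$. It follows that
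\[
\E\Bigl[\max_{n\le i<m}|b-x_i|\Bigr]\le\E\sqrt{M_n}.
\]
For every real $v$ we have $\sigma(v)e^{-v/2}+\sigma(-v)e^{v/2}=1/\cosh(v/2)$. Applying this once to $\theta$ and once to each hint gives
\[
\E\sqrt{M_n}=\frac1{\cosh(z/2)}\prod_{i=1}^{n}\frac1{\cosh(\Delta_i/2)}.
\]
The first factor is at most $1$. Since $\cosh v\ge1+v^2/2$, the product of $\cosh(\Delta_i/2)$ over an epoch of length $\ell$ is at least $(1+\frac{25}{8\ell})^{\ell}\ge1+\frac{25}{8}>4$. There are $s$ complete epochs among the first $n$ hints.
\end{proof}

We can now finish the proof. Since $\E b=\sigma(z)$,
\[
\sigma(z)-\E X=\sum_{i=1}^{m}\E[(b-x_{i-1})\one_{\tau=i}].
\]
The steps of epoch $s$ have $\Delta_i^2=25/m_s$ and $i-1\ge n_s$, and the events $\tau=i$ are disjoint. By Claims~\ref{cl:step} and~\ref{cl:discount}, their total contribution has absolute value at most $\frac{25}{2}\Lambda\,4^{-s}/m_s$. The term $i=m$ has absolute value at most $\E|b-x_{m-1}|\le4^{-L}$, by Claim~\ref{cl:discount} with $s=L$. Adding these bounds gives $\lambda_k$. \qed

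\subsection{From one phase to the whole game}

The next lemma says that an abort hands the survivors a position of exactly the same kind.

\begin{lemma}\label{lem:handover}
Suppose that a phase with $|S|=k\ge2$ starts from a position centered at $z$. Let $\V$ consist of $y[S]$, the noise used to draw $\theta$, all the hints, and all the variables $\eta_j^{U,i}$ with $U\subseteq A$. Then $\V$ determines $\tau$, $X$ and the party removed, if there is one. Given any value of $\V$ with $\tau\le m$, the next phase starts from a position centered at $z_{\tau-1}$.
\end{lemma}
\begin{proof}
The adversary is shown only $b$ and packages of sets $T\subseteq A$. The entries of such packages are indexed by sets $U\subseteq A$. So $\V$ determines the adversary's whole view, and hence $\tau$, the party removed and the adversary's new state. It also determines $X$ and the new columns of all sets $U\subseteq A$. This gives the first condition of Definition~\ref{def:centered}.

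Now consider the sets $U\subsetneq S$ with $U\not\subseteq A$. To each of them associate its old column and the variables $\eta_j^{U,i}$ for all $i$ and $j$. These collections are mutually independent. They are also independent of $\V$, because the only random column that enters $\V$ is that of $S$.

If $\tau=1$, the old packages stay in force. The new columns are then parts of the old ones, and $z_{\tau-1}=z$, so the second condition holds.

If $2\le\tau\le m$, the packages in force are the $Y_{T,\tau-1}$. Given $\V$, the number $d_{\tau-1}$ is a constant. By \eqref{eq:update}, the new column of $U$ is then a function of the collection associated with $U$, so the new columns are independent. By Claim~\ref{cl:noise}, their entries satisfy
\[
Y_{T,\tau-1}[U]\sim z+R_k+d_{\tau-1}+\eta_{|T|+1}+\dots+\eta_k\sim z_{\tau-1}+R_{|T|}.\qedhere
\]
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:fixed}}

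Let $\varepsilon_1=0$ and $\varepsilon_k=\lambda_2+\dots+\lambda_k$. We prove by induction on $k$ that, from any position centered at $z$ with $k$ active parties,
\begin{equation}\label{eq:induction}
|\Pr[\text{output}=1]-\sigma(z)|\le\varepsilon_k.
\end{equation}
If $k=1$, the remaining party is honest. The output is $1$ when $y[S]+\eta_1>0$, where $y[S]\sim z+R_1$. This has probability $\sigma(z)$ by Claim~\ref{cl:noise}.

Let $k\ge2$ and condition on $\V$. If $\tau=\infty$, the output is $b=X$. Otherwise Lemma~\ref{lem:handover} and the induction hypothesis apply to the next phase. In both cases
\[
|\Pr[\text{output}=1\mid\V]-X|\le\varepsilon_{k-1}.
\]
Taking expectations and using Lemma~\ref{lem:phase} gives \eqref{eq:induction}.

Condition on the adversary's coins and on the initial columns of the sets $U\subseteq A$. The initial position is then centered at $0$, so the bias is at most $\varepsilon_t$. Since $\sum_{k=2}^tk2^{k-1}=(t-1)2^t$, this is the stated bound. \qed

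\subsection{The geometric rule}

\subsubsection{Proof of Theorem~\ref{thm:geo}}

By the Cauchy--Schwarz inequality,
\[
(m-1)\,C=\Bigl(\sum_{s=0}^{L-1}m_s\Bigr)\Bigl(\sum_{s=0}^{L-1}\frac{4^{-s}}{m_s}\Bigr)\ge\Bigl(\sum_{s=0}^{L-1}2^{-s}\Bigr)^2,
\]
with equality exactly when $m_s$ is proportional to $2^{-s}$. Under the budget $\sum_sm_s=2^L-1$, this means $m_s=2^{L-1-s}$. For this rule $C=2^{1-L}\sum_s2^{-s}<4/m$ and $4^{-L}=1/m^2$. By Theorem~\ref{thm:fixed}, the bias is at most
\[
\frac{50(t-1)2^t}{m}+\frac{t-1}{m^2}\le\frac{50\,t2^t}{m}.
\]
\qed

\subsection{Removing the dealer}

It remains to implement the game, which we do by the standard method of \cite{MNS,BOO,HT}. Lemma~\ref{lem:precision} in the appendix replaces the real numbers by finite strings, at a negligible cost in bias. The dealer is then efficient, since a table has at most $m3^t$ entries.

\subsubsection{Proof of Theorem~\ref{thm:main}}

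If $r<2ct$, the claimed bound is trivial, and one party may simply broadcast a bit. Otherwise let $m\ge2$ be the largest power of two with $ctm\le r$, and use the geometric rule.

\paragraph{The protocol.} Say that a set $T$ \emph{holds} a string if the string is split into uniformly random XOR shares, one for each member of $T$. Each member knows its own share and an opening of a commitment to it, and all active parties know the commitments. The functionality that creates a sharing also creates the commitments, including any public parameters they need.

Each step of the game is one call, by the active set $S$, to a functionality with identifiable abort. The current commitments are public parameters of the call. The private inputs are the relevant shares and their openings. If an opening is invalid, the functionality outputs only the name of the first party responsible, and this counts as an abort by that party. Otherwise it acts as follows.
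\begin{itemize}
\item In step $1$ it reconstructs $Y_S$, or samples $Y_S$ if this is still an initial package. It samples the table, makes $S$ hold the table, and makes every nonempty $T\subsetneq S$ hold $Y_{T,1}$.
\item In step $i$ with $1<i<m$, it reconstructs the table and makes every nonempty $T\subsetneq S$ hold $Y_{T,i}$.
\item In step $m$ it reconstructs the table and gives $b$ to all active parties.
\end{itemize}
After an abort, the parties remove the named party, keep their shares of the packages in force, and begin a new phase. A party left alone has its package in the clear, or samples it if it is an initial package, and finishes locally.

There are at most $(t-1)m$ calls, and hence at most $r$ rounds. In the first phase, $b$ is a uniform bit independent of the entries $y[U]$ with $U\ne S$. We sample it directly as such, so an honest execution gives an exactly uniform output.

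\paragraph{Security.} The calls are sequential. By the modular composition theorem \cite{Canetti}, we may replace them by their ideal versions, changing the distribution of the honest outputs only negligibly. In the ideal calls the honest parties are never named. They agree on the active set, on the commitments and on the output.

By binding, except with negligible probability, every accepted share is the share that was dealt. Next, replace each commitment to an honest share by a commitment to zeros, and omit the check of honest openings. These openings are never given to the adversary, and the whole experiment is efficient. By hiding, the output distribution again changes only negligibly.

In the resulting experiment, the corrupted shares of any string held by a set with an honest member are uniform and independent of that string. This covers every table, and every package $Y_{T,i}$ with $T\not\subseteq A$. The shares of a package with $T\subseteq A$ are a random sharing of a package that the dealer game shows to the adversary. An adversary in the dealer game can therefore simulate the entire view and abort at the same steps. It simulates an invalid opening, or a refusal to supply inputs, by ignoring what the step shows and naming the party concerned. Initial packages are independent and are never shown, so it makes no difference that they are sampled only when needed.

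By Theorem~\ref{thm:geo} and Lemma~\ref{lem:precision}, the protocol has bias at most $50\,t2^t/m$. Since $m>r/(2ct)$, this is at most $100\,c\,t^22^t/r$. \qed

\section{Future Work}

\subsection{Many parties}

Our bound is optimal in $r$ for fixed $t$, but we do not know the optimal dependence on $t$. The factor $2^t$ counts the noisy copies of the state that a coalition can read in one step. It cannot be replaced by a polynomial in $t$ for all $t$, because of the lower bound of \cite{BHMO}. It would be interesting to find the number of parties at which bias $\tilde\Omega(1/\sqrt r)$ becomes unavoidable. Theorem~\ref{thm:main} shows that this number is at least $(\frac12-o(1))\log_2r$.

\subsection{Other functionalities}

We used the fact that the state of a coin is a single number, on which hints act by addition. An outcome with several values has a vector of log-odds with the same property. We have not studied whether this leads to equally fair protocols for general sampling tasks, or for functions of private inputs.

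\appendix
\section{Finite Precision}

Rounding needs some care, because the adversary could in principle learn something from rounding errors. We avoid this by storing the packages of smaller sets more coarsely.

\begin{lemma}\label{lem:precision}
Let $t=O(\log\kappa)$ and $m=\mathrm{poly}(\kappa)$. There is a polynomial-time dealer, whose packages are strings of fixed polynomial length, such that the bias of its game exceeds that of Definition~\ref{def:dealer} by at most a negligible amount.
\end{lemma}
\begin{proof}
Let $h_l=2^{-\kappa l}$. The finite dealer follows Definition~\ref{def:dealer}, but it rounds each entry of a package for $l$ parties down to a multiple of $h_l$.

All the noise variables are obtained from uniform variables by logarithms and arithmetic, since a Gamma variable of integer shape is a sum of exponentials. So, from polynomially many bits of these uniform variables, the finite dealer can compute each initial entry, and each quantity added to a stored entry, to within $h_{t+1}$. This fails with probability at most $2^{-\kappa}$ per quantity, where we also count as a failure any value too large for the fixed length. Each hint can be sampled with the same failure probability.

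Take any adversary for the finite game. Run it in the exact game by rounding everything it is shown, and couple the two games through their uniform variables. We claim that, except with negligible probability, the bits and hints of the two games agree, and every stored entry is the rounding of the exact entry.

Suppose that this holds at the start of a phase with $k$ parties. Consider a new entry of a package for $l<k$ parties. Before rounding, the finite dealer's value is within $2h_k$ of the exact value. The two roundings agree unless the exact value is within $2h_k$ of a multiple of $h_l$. The exact value contains an independent summand $\eta_k$. Its density $f$ is unimodal and at most $k/2$, so $\sum_{j\in\mathbb Z}f(u+jh_l)\le1/h_l+k/2$ for every $u$. The probability of disagreement is therefore at most
\[
4h_k\,(1/h_l+k/2)=O(t2^{-\kappa}).
\]
The same estimate applies to the initial entries, because $R_l\sim R_{l+1}+\eta_{l+1}$. The signs $\theta$ agree unless the exact sum that defines $\theta$ is within $2h_k$ of zero. That sum contains an independent summand $\eta_1$, so this has probability $O(2^{-\kappa})$.

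The game uses $O(tm3^t)$ entries, hints and signs, which is polynomial in $\kappa$. A union bound proves the claim. When the claim holds, the adversary has the same view in both games, and the outputs are equal.
\end{proof}

\end{document}
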